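\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\sV}{\mathsf V}
\newcommand{\tX}{\widetilde X}
\newcommand{\one}{\mathbf 1}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

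\title{\bf Modular invariance and sewing for (logarithmic) twisted modules associated to arbitrary automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the modular invariance of twisted genus-one correlation functions for a $C_2$-cofinite vertex operator algebra $V$ of CFT type and its full automorphism group. The automorphisms need not be of finite order, semisimple, inner or mutually commuting, and $V$ need not be rational. This is the genus-one case of a sewing theorem for conformal blocks on compact Riemann surfaces with flat $\mathrm{Aut}(V)$-bundles. In every genus, pseudo-$q$-traces over twisted modules converge on the whole sewing domain and give all conformal blocks on the sewn surface. If $V$ is also rational and self-contragredient, we prove that it is $g$-rational for every automorphism $g$, so that ordinary traces suffice.
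\end{abstract}

\section{Introduction}

An orbifold conformal field theory is built from a vertex operator algebra $V$ and a group of automorphisms of $V$. Its sectors are twisted modules. They are tied together by modular invariance, which exchanges the automorphism that twists a module with an automorphism inserted in the trace. Huang conjectured that twisted (logarithmic) intertwining operators have such a modular invariance property under suitable conditions on $V$; see \cite[Section 1]{HY} and \cite{H3}.

Many automorphism groups, including those of affine, lattice and triplet algebras, have positive dimension. Twisted modules for a general automorphism $g$ were defined by Huang \cite{H1}, and their Jacobi identity was found by Bakalov \cite{B}. Their vertex operators involve logarithms when $g$ is not semisimple. Huang and Yang \cite{HY} constructed associative algebras that govern these modules, and named the modular invariance of $q$-(pseudo-)traces of twisted vertex operators as a goal of the theory.

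Without twisting, modular invariance is due to Zhu \cite{Z} in the rational case and to Miyamoto \cite{M} in the $C_2$-cofinite case. Huang \cite{H4} proved it for logarithmic intertwining operators, using work of Fiordalisi \cite{F}. Factorization and sewing in higher genus were established by Damiolini, Gibney and Tarasca \cite{DGT} and Gui \cite{G} for rational algebras, and by Gui and Zhang \cite{GZ1,GZ2} for $C_2$-cofinite algebras.

For automorphisms of finite order, Dong, Li and Mason \cite{DLM} proved modular invariance under twisted rationality hypotheses. Carnahan and Miyamoto \cite{CM} verified these hypotheses for strongly rational $V$. Conformal blocks twisted by finite groups were introduced in \cite{FS}. Recently Riesen \cite{R} proved that finite orbifolds preserve strong rationality, and Xu \cite{X} constructed the crossed braided category of twisted modules for a finite group. Traces with insertions generated by weight-one currents have also been studied; see \cite{KM,AEL}. These results do not cover a general automorphism, whose fixed point subalgebra need not be $C_2$-cofinite and which need not come from a current.

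In this paper we prove modular invariance for all automorphisms of a $C_2$-cofinite vertex operator algebra of CFT type. We deduce it from a theorem valid in every genus. To each $g$ we attach an associative algebra $\E_g$, a version of the $g$-twisted universal enveloping algebra of \cite{HY} with an idempotent $e_\lambda$ for each conformal weight. Suppose that a surface $\tX$ with a flat $\mathrm{Aut}(V)$-bundle is sewn at two punctures with monodromies $g$ and $g^{-1}$, giving a surface $X_\tau$. Our main result, Theorem \ref{main}, says that
\[
\psi\longmapsto\sum_\lambda\psi\bigl(\,\cdot\otimes q^{L(0)}e_\lambda\bigr),\qquad q=e^{2\pi i\tau},
\]
converges wherever the sewing is defined. Moreover, it is an isomorphism from the conformal blocks on $\tX$ with $\E_g$ inserted onto the conformal blocks on $X_\tau$.

In genus one this gives the modular invariance of pseudo-$q$-traces with any number of twisted insertions (Theorem \ref{modular}). In particular, it solves the problem of Huang and Yang on twisted vertex operators (Corollary \ref{vertex}). For strongly rational $V$ we also prove that $g$-twisted modules are completely reducible for every $g$ (Theorem \ref{rational}). Hence the theorem of Dong, Li and Mason holds for every commuting pair in $\mathrm{Aut}(V)$, with no further hypothesis. For holomorphic $V$, the spaces of twisted conformal blocks are lines in all genera.

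Throughout, a twisted intertwining operator means a three-point conformal block on the sphere. We do not carry out the comparison with the analytic axioms of \cite{H2,DH}. No such comparison is needed for the statements about twisted vertex operators and twisted modules.

Infinite order causes a difficulty that is absent from the earlier theory. A Dehn twist along a nonseparating neck changes the flat bundle, and in general no power of it restores the bundle. So the family $X_\tau$ is not defined over any finite cover of the punctured $q$-disc, and the usual differential equation with a regular singular point at $q=0$ is not available. Correspondingly, the weights of a twisted module can lie in infinitely many cosets of $\Z$, and the Jordan blocks of $L(0)$ can be arbitrarily large. We work instead with series in the monomials $\tau^jq^\lambda$, $\lambda\in\C$. We construct sections on $X_\tau$ by a Neumann series and prove convergence in a half-strip. We then reach the whole domain by varying the flat bundle in a complex torus.

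Several ideas are taken from the untwisted theory. The algebra $\E_1$, its use in place of pseudo-traces, and the recovery of a conformal block from the logarithm-free terms of an expansion are due to Gui and Zhang \cite{GZ1,GZ2}. The use of induced modules for Lie algebras of sections is standard since \cite{TUY}. The use of differential equations to prove convergence follows \cite{Z,G}. We do not assume the untwisted sewing theorem.

Section 2 treats twisted modules and the algebra $\E_g$, and Section 3 treats twisted conformal blocks. In Section 4 we state the sewing theorem and prove its formal version. Section 5 proves convergence. Modular invariance is proved in Section 6, and the results on rational algebras in Section 7.

\section{Twisted modules and the twisted mode algebra}

We fix a vertex operator algebra $V=\bigoplus_{n\ge0}V_n$ with $V_0=\C\one$, conformal vector $\omega\ne0$ and central charge $\cc$. We assume that $C_2(V)=\mathrm{span}\{u_{-2}v\}$ has finite codimension. Choose $k_0\ge2$ with $V_n\subset C_2(V)$ for $n>k_0$. Then $V_{\le k_0}$ generates $V$. Put $G=\mathrm{Aut}(V)$.

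For $g\in G$, write $g=e^{2\pi iA}$, where the eigenvalues of $A$ have real part in $[0,1)$. The operator $A$ commutes with the Virasoro operators, and its nilpotent part $\mathcal N$ is a derivation of $V$. A vector is \emph{homogeneous} if it lies in some $V_k$ and in a generalized eigenspace of $A$.

Let $\sV_g$ be the span of the expressions
\[
v[n]=x^{A+n}v\,dx\qquad(v\in V,\ n\in\Z),
\]
and let $\sV_g^k$ be the span of those with $v\in V_{\le k}$. Let $\nabla=dx\,(\partial_x+L(-1))$, a map from $x^AV[x,x^{-1}]$ to $\sV_g$. For $f=(x_1-x_2)^l\,u[m]\otimes v[n]$, $l\in\Z$, put
\[
\mu(f)=\Res_{x_0}x_0^l\,Y\bigl((x+x_0)^{A+m}u,x_0\bigr)x^{A+n}v\,dx\in\sV_g .
\]
The bracket $[\sigma_1,\sigma_2]=\mu(\sigma_1\otimes\sigma_2)$ makes $\g=\sV_g/\mathrm{im}\,\nabla$ a Lie algebra. Let $U$ be its enveloping algebra.

\begin{defn}
A \emph{weak $g$-twisted module} is a $\g$-module $W$ such that $v[n]w=0$ for $n$ sufficiently large, $\one[-1]$ is the identity, and the operator
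\begin{equation}\label{jacobi}
\mathcal J(f)=\sum_{j\ge0}(-1)^j\binom lj\Bigl(u[m+l-j]v[n+j]-(-1)^lv[n+l-j]u[m+j]\Bigr)-\mu(f)
\end{equation}
vanishes for every $f$ as above.
\end{defn}

The twisted vertex operators are given by $Y^g(x^Av,x)=\sum_nv[n]x^{-n-1}$. The condition $\mathcal J(f)=0$ is the twisted Jacobi identity of \cite{B}. For graded modules it is equivalent to the duality property of \cite{H1}, by \cite[Theorem 2.10]{HY}. We do not include an action of $g$ in the data. On the modules below, $e^{-2\pi iL(0)}$ provides one.

Put $\ell=\omega[1]$, which acts as $L(0)$. On $\g$, the operator $\mathrm{ad}\,\ell$ is induced by
\[
D(v[n])=\bigl((L(0)-1-n-A)v\bigr)[n].
\]
The generalized eigenvalues of $D$ grade $\sV_g$, $\g$ and $U$. We call them \emph{degrees}.

The next lemma is a twisted version of the spanning set theorems of \cite{Bu,M}. See \cite{T} for related cofiniteness results.

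\begin{lemma}\label{finite}
Let $W$ be a finitely generated weak $g$-twisted module.
\begin{enumerate}
\item $W$ is the direct sum of the generalized eigenspaces $W_{[\lambda]}$ of $L(0)$, and $\bigoplus_{\re\lambda\le r}W_{[\lambda]}$ is finite dimensional for every $r$.
\item For $N\ge2$, the span $C_N(W)$ of the vectors $v[n]w$ with $v\in V_{\le k_0}$ and $n\le-N$ has finite codimension.
\item The weights of $W$ lie in finitely many translates of a monoid generated by finitely many numbers of positive real part.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W^0$ be the span of a finite set of generators. Filter $W$ by the spans of the vectors $v_1[n_1]\cdots v_j[n_j]w$ with $w\in W^0$ and $\sum\wt v_i\le p$. A mode of $v\in V_k$ induces an operator of degree $k$ on $\mathrm{gr}\,W$. Let $\bar v(x)$ be the generating series of these operators.

By \eqref{jacobi} with $l=0$, all these operators commute. So a mode that kills $W^0$ induces zero, and $\bar v(x)$ is a Laurent series. We have $\overline{L(-1)v}(x)=0$. By \eqref{jacobi} with $l=-1$, for homogeneous $u,v$ the series $\overline{u_{-1}v}(x)$ equals $\bar u(x)\bar v(x)$ up to a power of $x$. Hence $\bar v(x)=0$ for $v\in C_2(V)$, and $\bar v(x)$ is nilpotent if $\wt v>0$. The coefficients of a nilpotent Laurent series over a commutative ring are nilpotent, as one sees modulo each prime ideal.

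It follows that $W$ is spanned by ordered monomials in modes $v[n]$, applied to $W^0$, with the following restrictions. The vector $v$ runs through a homogeneous basis of $V_1\oplus\dots\oplus V_{k_0}$. The index $n$ is bounded above and increases from left to right. The exponent of $v[n]$ is bounded in terms of $v$ and $n$. Only finitely many such monomials have all $n>-N$, which proves (2).

Only finitely many of these modes, and hence of these monomials, have degree with real part below a given bound. Apply this to the external direct sum $\bigoplus_dU_dW^0$, which is a finitely generated weak module mapping onto $W$. Each summand is finite dimensional and is preserved by $L(0)$. Thus $L(0)$ is locally finite on $W$, and we may take the generators to be generalized eigenvectors. The spanning set now gives (1) and (3).
\end{proof}

Let $\cC_g$ be the category of weak $g$-twisted modules satisfying (1). Let $\Lambda$ be the set of all weights of its objects.

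\begin{prop}\label{weights}
There is a finite set $\Lambda_0$ such that every nonzero object of $\cC_g$ has a weight in $\Lambda_0$. Every object has finite length, and there are finitely many simple objects. The set $\Lambda$ has the form described in Lemma \ref{finite}(3).
\end{prop}

\begin{proof}
Let $M^0$ be the universal weak module generated by a vector that is killed by all $U_d$ with $\re d<0$. By Lemma \ref{finite}, a nonzero polynomial in $L(0)$ kills the generator. Let $\Lambda_0$ be its set of roots. In any object of $\cC_g$, a weight vector whose weight has minimal real part is an image of this generator. So its weight is in $\Lambda_0$. The length of an object $M$ is therefore at most $\sum_{\lambda\in\Lambda_0}\dim M_{[\lambda]}$. Every simple object is a quotient of $M^0$, so $\Lambda$ is the set of weights of $M^0$.
\end{proof}

The change of coordinate $y=1/x$, $\log y=-\log x$, acts on $V$ through $e^{yL(1)}(-y^{-2})^{L(0)}$. It gives an isomorphism $\sigma\mapsto\sigma^\dagger$ from $\sV^k_{g^{-1}}$ to $\sV^k_g$ that reverses degrees. The graded dual $M'$ of $M\in\cC_g$, with
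\[
\langle\sigma m',m\rangle=-\langle m',\sigma^\dagger m\rangle,
\]
is the contragredient module \cite{H2}. It belongs to $\cC_{g^{-1}}$.

\begin{defn}
Let $e_\lambda\in\prod_M\End M$ be the projection to weight $\lambda$, where $M$ runs through the isomorphism classes in $\cC_g$. The \emph{$g$-twisted mode algebra} $\E=\E_g$ is the span of the elements $ae_\lambda$ with $a\in U$ and $\lambda\in\Lambda$.
\end{defn}

We have $ae_\lambda=e_{\lambda+d}a$ for $a\in U_d$. Thus $\E$ is an associative algebra and a $U$-bimodule. Since $\re\Lambda$ is bounded below, $\E e_\lambda$ is a cyclic weak module and hence belongs to $\cC_g$. Similarly $e_\lambda\E\in\cC_{g^{-1}}$, with $\sigma$ acting as right multiplication by $-\sigma^\dagger$. In particular, each $e_{\lambda'}\E e_\lambda$ is finite dimensional.

Put $e=\sum_{\lambda\in\Lambda_0}e_\lambda$. The module $\E e_\lambda/\E e\E e_\lambda$ has no weight in $\Lambda_0$, so
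\begin{equation}\label{full}
\E e\E=\E .
\end{equation}
If $\cC_g$ is semisimple, the density theorem gives
\begin{equation}\label{ss}
\E_g=\bigoplus_{M\ \mathrm{simple}}M\otimes M'.
\end{equation}

\section{Twisted conformal blocks}

We recall the following local facts from \cite[Chapters 6, 17 and 19]{FB}. A Riemann surface carries vector bundles $\mathcal V^k\subset\mathcal V^{k+1}\subset\cdots$ with fibres $V_{\le k}$ and union $\mathcal V$. Each local coordinate trivializes them, and the transition functions are built from the $L(n)$ with $n\ge0$. The connection $\nabla$ is independent of the coordinate. So is the operation $\mu$, which takes sections of $(\mathcal V\otimes\Omega)^{\boxtimes2}$ with poles on the diagonal to sections of $\mathcal V\otimes\Omega$. The Lie derivative along $\xi(z)\partial_z$ of a section $\sigma$ of $\mathcal V\otimes\Omega$ is
\begin{equation}\label{lie}
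\mathrm{Lie}_\xi\,\sigma=\nabla(\iota_\xi\sigma)-[\xi\omega\,dz,\sigma].
\end{equation}
The sections $(\xi\omega+\eta\one)dz$ form an extension of the tangent sheaf by $\Omega$. We call them \emph{Virasoro sections}, with \emph{symbol} $\xi\partial_z$. The group $G$ preserves these structures and fixes the Virasoro sections. So all of this holds for the twist $\mathcal V_P$ of $\mathcal V$ by a flat $G$-bundle $P$.

\begin{defn}
A \emph{twisted surface} $X$ consists of a compact Riemann surface $C$, marked points $p_i$ with local coordinates $z_i$, a flat $G$-bundle $P$ on $C\setminus\{p_i\}$, and a framing at each $p_i$. A \emph{framing} is a flat trivialization of $P$ over the universal cover of a punctured disc, with coordinate $\log z_i$. Every component of $C$ is required to contain a marked point.
\end{defn}

In the framing at $p_i$, sections of $\mathcal V_P$ satisfy $\sigma(e^{2\pi i}z_i)=g_i\sigma(z_i)$, where $g_i\in G$ is the \emph{monodromy}. If $g_i=e^{2\pi iA_i}$, the frames $z_i^{A_i}v\,dz_i$ extend $\mathcal V_P^k\otimes\Omega$ to a vector bundle $E^k$ on $C$. Let $\cL^k(X)$ be the space of its sections with poles only at the marked points, and let $\cL(X)=\bigcup_k\cL^k(X)$.

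Let $W=\bigotimes W_i$ with $W_i\in\cC_{g_i}$. A section $\sigma\in\cL(X)$ acts on $W$ by the sum of its Laurent expansions. The space of \emph{conformal blocks}, or simply \emph{blocks}, is the dual of the space of coinvariants:
\[
\CB(X;W)=\bigl(W/\cL(X)W\bigr)^*.
\]

In a \emph{family} of twisted surfaces, the curve, the points, the coordinates and the transition functions of $P$ depend holomorphically on a parameter, while the $g_i$ are fixed. The family is \emph{isomonodromic} if the transition functions are locally constant on the total space.

\begin{lemma}\label{reduce}
For a family over a sufficiently small polydisc $\mathcal B$, there are a finite-dimensional subspace $W_0\subset W$ and a linear map $\rho:W\to W_0\otimes\mathcal O(\mathcal B)$ with the following properties. The map $\rho$ is the identity on $W_0$, and each $w-\rho(w)$ is a finite sum of terms $\sigma w'$, where $\sigma$ is a holomorphic family of sections. In particular, $\CB(X;W)$ is finite dimensional.
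\end{lemma}

\begin{proof}
Choose $N\ge2$ such that $H^1(E^k((N-1)\sum p_i))=0$ on all fibres for $k\le k_0$. Let $v\in V_k$ be homogeneous, $k\le k_0$, and let $n\le-N$. By Grauert's theorem, there is a family of sections whose expansion is $v[n]$ at a given $p_i$ and zero at the other points, modulo terms $v'[n']$ with $\wt v'\le k$ and $n'>-N$. We have
\[
\re\deg v[n]>k+N-2\ge\re\deg v'[n'].
\]
Let $W_0$ be the tensor product of graded complements of the $C_N(W_i)$. Induction on the real part of the total weight defines $\rho$. The induction is valid by Lemma \ref{finite}(1).
\end{proof}

\begin{thm}\label{connection}
In an isomonodromic family, the spaces of blocks form a vector bundle with a projectively flat connection, natural in the $W_i$.
\end{thm}

\begin{proof}
Work over a small, relatively compact polydisc. The sheaf of coinvariants is the quotient of $W_0\otimes\mathcal O$ by the subsheaf generated by the global sections $\rho(\sigma w)$, so it is coherent. Every section on one fibre extends to the family if we allow poles of high enough order. Hence the fibres of this sheaf are the spaces of coinvariants.

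Lift a coordinate vector field $\partial$ of the base to the total space, allowing poles along the marked points. Near $p_i$ the lift has the form $\partial+\xi_i\partial_{z_i}$. Since $P$ is flat on the total space, the lift acts on families of sections by Lie derivative. By \eqref{lie}, the operator $\partial-\sum_i\xi_i\omega\,dz_i$ descends to the coinvariants. A coherent sheaf with a connection is locally free. The horizontal families of blocks are those satisfying
\begin{equation}\label{horizontal}
\partial\phi(w)=-\phi\Bigl(\sum_i(\xi_i\omega\,dz_i)w\Bigr).
\end{equation}

A vertical meromorphic vector field is the symbol of a global Virasoro section, so it acts on coinvariants by a scalar. Thus a change of lift changes the connection by a scalar. The curvature in two directions is the action of a vertical vector field plus the central term $\frac{\cc}{12}\sum_i\Res\xi_i'''\tilde\xi_i$, where $\xi_i,\tilde\xi_i$ belong to the two lifts. So it is also a scalar.
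\end{proof}

When $M_1$ and $M_2'$ are among the inserted modules, we regard a block as a collection of operators from $M_1$ to $\prod_\lambda(M_2)_{[\lambda]}$.

Let $h\in G$ commute with $g$. Consider the sphere with marked points $0,1,\infty$, coordinates $x,x-1,1/x$, and the flat bundle on $\C^\times$ with monodromy $g$. Frame it by its trivialization over the $\log x$-plane, except that expansions at $\infty$ are multiplied by $h^{-1}$.

\begin{lemma}\label{vacuum}
The blocks on this sphere with $M_1,V,M_2'$ at $0,1,\infty$ are exactly the maps $\chi(v)=\hat h\,Y^g(v,1)$, where $\hat h:M_1\to M_2$ satisfies
\begin{equation}\label{hhat}
Y^g(v,x)\hat h=\hat h\,Y^g(hv,x).
\end{equation}
\end{lemma}

\begin{proof}
These maps are blocks by the Jacobi identity. Conversely, sections that are regular at $1$ kill $\one$. So $\hat h=\chi(\one)$ satisfies \eqref{hhat}. In particular it commutes with $L(0)$ and takes values in $M_2$. Every $v$ has the form $\sigma\one$ for a global section $\sigma$, so $\chi(\one)$ determines $\chi$.
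\end{proof}

\section{The sewing theorem and its formal version}

Let $\tX$ be a twisted surface with marked points $p_1,\dots,p_n,p',p''$, such that every component contains some $p_i$. Suppose that the monodromies at $p',p''$ are $g,g^{-1}$. Suppose also that the coordinates $x,y$ at these points identify disjoint neighbourhoods, containing no $p_i$, with discs of radii $r',r''$.

For $q=e^{2\pi i\tau}$ with $|q|<r'r''$, remove the discs $|x|\le|q|/r''$ and $|y|\le|q|/r'$. Glue the remaining annuli, with their framings, by
\[
\log x+\log y=2\pi i\tau .
\]
This gives an isomonodromic family $X_\tau$ over a half-plane.

For a section $\sigma$, let $\sigma'$ be its expansion in $x$, and let $\sigma^\dagger$ be the image under $\dagger$ of its expansion in $y$. Both are infinite sums of elements of $\sV_g$. A section on the cut surface descends to $X_\tau$ exactly when its \emph{jump} $\sigma'-q^D\sigma^\dagger$ is zero.

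Put $\partial=(2\pi i)^{-1}d/d\tau$. Since poles at the $p_i$ are allowed, there is, locally in $\tau$, a holomorphic family $\nu$ of Virasoro sections with jump $\ell$. Its symbol defines a lift of $\partial$. We normalize the connection by
\begin{equation}\label{tau}
\partial\phi(w)=-\phi(\nu w).
\end{equation}
On blocks, any other section with jump $\ell$ gives the same equation.

Let $W=W_1\otimes\dots\otimes W_n$. Let $\CB(\tX;W\otimes\E)$ be the space of linear functions $\psi$ on $W\otimes\E$ such that
\begin{equation}\label{ward}
\psi(\sigma w\otimes a)+\psi(w\otimes\sigma'a)-\psi(w\otimes a\sigma^\dagger)=0\qquad(\sigma\in\cL(\tX)).
\end{equation}
Define
\[
\cS\psi(w)=\sum_{\lambda\in\Lambda}\psi\bigl(w\otimes q^{L(0)}e_\lambda\bigr).
\]
Each term is $q^\lambda$ times a polynomial in $\tau$.

\begin{thm}\label{main}
The series $\cS\psi(w)$ converges absolutely and locally uniformly for $|q|<r'r''$. Its sum is a family of blocks satisfying \eqref{tau}. For every such $\tau$, the map
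\[
\cS:\CB(\tX;W\otimes\E_g)\longrightarrow\CB(X_\tau;W)
\]
is an isomorphism. If $\tX$ and $\psi$ depend holomorphically on a parameter, the convergence is locally uniform in the parameter as well.
\end{thm}

The proof occupies the rest of this section and the next.

Let $\F$ be the ring of formal series $\sum_{\lambda\in\C}f_\lambda$, with $f_\lambda\in q^\lambda\C[\tau]$, that have finitely many terms in each half-plane $\re\lambda\le r$. Let $\F_{\ge r}$ consist of the series supported in $\re\lambda\ge r$. Put $R=\F_{\ge0}$ and $R_r=R/\F_{\ge r}$. For a vector space $Z$, put $Z_R=\varprojlim Z\otimes R_r$.

Write $\sV_g=\sV_+\oplus\sV_-$, where the degrees have real part $>0$ in $\sV_+$ and $\le0$ in $\sV_-$. Decompose $\g$ in the same way. Let $Q$ act as $q^D$ on $\sV_+$ and as $q^{-D}$ on $\sV_-$. Set
\[
j_0\sigma=\sigma'_++\sigma^\dagger_-,\qquad j_1\sigma=\sigma^\dagger_++\sigma'_-,\qquad j=j_0-Qj_1 .
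\]
For meromorphic $\sigma$ the sum $j_0\sigma$ is finite, so $j$ maps $\cL^k(\tX)_R$ to $(\sV^k_g)_R$. We call a formal section $\sigma$ \emph{sewable} if $j\sigma=0$, that is, if its jump vanishes.

For each $k$, choose $N$ so large that
\begin{equation}\label{Fk}
F^k=E^k\bigl((N-1)\textstyle\sum p_i-kp'-kp''\bigr)
\end{equation}
has $H^1(F^k)=0$. Then there is a linear map $s:\sV^k_g\to\cL^k(\tX)$ such that $j_0s=1$, the poles of $s(b)$ at the $p_i$ have order less than $N$, and $K=j_1s$ produces only degrees $d$ with $|\re d|\ge1$. The coefficients of $QK$ lie in $\F_{\ge1}$. So $js=1-QK$ is invertible, $j$ is surjective, and
\begin{equation}\label{J}
J=1-s(1-QK)^{-1}j
\end{equation}
is a projection onto the sewable sections. For $k=2$, the formal section $\nu=-s(1-QK)^{-1}\ell$ has jump $\ell$. The same argument shows that $j$ is surjective for sections of $\mathcal V_P$, where $D=L(0)-x\partial_x$. We have $j\nabla=\nabla j$.

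A \emph{formal block} is a linear map $\phi:W\to\F_{\ge r_0}$, for some $r_0$, whose continuous $R$-linear extension kills $\sigma w$ for all sewable $\sigma$. It is \emph{horizontal} if it satisfies \eqref{tau}.

\begin{lemma}\label{extend}
For every formal block $\phi$ there is a unique trilinear map $\Phi$ on $W\times U\times U$, with values in some $\F_{\ge r_0}$, such that $\Phi(w;1,1)=\phi(w)$ and
\begin{align}
&\Phi(w;a\,(q^Du),b)=\Phi(w;a,ub)&&(u\in\g),\label{E1}\\
&\Phi(\sigma w;a,b)+\Phi(w;\sigma'a,b)-\Phi(w;a,b\sigma^\dagger)=0&&(\sigma\in\cL(\tX)).\label{E2}
\end{align}
The map $\partial\phi+\phi\circ\nu$ is again a formal block. The block $\phi$ is horizontal if and only if
\begin{equation}\label{E3}
\partial\Phi(w;a,b)=\Phi(w;a\ell,b).
\end{equation}
\end{lemma}

\begin{proof}
For homogeneous $a,b$, equation \eqref{E1} forces $\Phi(w;a,b)$ to lie in $\F_{\ge r_0-\re\deg a}$ and in $\F_{\ge r_0+\re\deg b}$. So the sums in \eqref{E2} converge. After multiplying by a power of $q$, we may assume that all values lie in $R$. It suffices to prove existence and uniqueness over each $R_r$.

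Let $\g'$ and $\g^\dagger$ be the completions of $\g$ in which the expansions $\sigma'$ and $\sigma^\dagger$ lie. Expansion gives a homomorphism of Lie algebras over $R_r$,
\[
\mathfrak l=(\cL(\tX)/\mathrm{im}\,\nabla)\otimes R_r\longrightarrow\mathfrak k=(\g'\oplus\g^\dagger)\otimes R_r .
\]
The formula for $j$ defines a split surjection $\mathfrak k\to\g\otimes R_r$. Its kernel $\mathfrak a$ is topologically spanned by the pairs $(q^Du,u)$ with $u\in\g_+$ and $(u,q^{-D}u)$ with $u\in\g_-$. It is a subalgebra because $q^D$ preserves brackets.

Let $I$ be the $\mathfrak k$-module induced from the trivial $\mathfrak a$-module $R_r\epsilon$. Write the action of $(u,0)$ as left multiplication by $u$, and that of $(0,u)$ as right multiplication by $-u$. By the Poincar\'e--Birkhoff--Witt theorem, $I$ is the $U\otimes R_r$-bimodule generated by $\epsilon$, subject to the relations that the above pairs kill $\epsilon$. These relations correspond to \eqref{E1}. Infinite sums act termwise, because a sufficiently remote tail lies in $\mathfrak a$, as do its iterated commutators with any given finite list of elements. Thus $\Phi$ modulo $\F_{\ge r}$ is an $\mathfrak l$-invariant $R_r$-linear map $W\otimes I\to R_r$.

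The map $\mathfrak l\to\mathfrak k/\mathfrak a$ is surjective. We claim that its kernel $\mathfrak l_0$ is the image of the sewable sections. Indeed, if $j\sigma=\nabla f$ over $R_r$, choose a section $\tilde f$ of $\mathcal V_P$ with $j\tilde f=f$. Then $\sigma-\nabla\tilde f$ is congruent to the sewable section $J(\sigma-\nabla\tilde f)$.

All these Lie algebras are projective over $R_r$, and $\mathfrak l/\mathfrak l_0\cong\mathfrak k/\mathfrak a$ is free. By the Poincar\'e--Birkhoff--Witt theorem again, $I$ is the $\mathfrak l$-module induced from the trivial $\mathfrak l_0$-module. Hence the $\mathfrak l_0$-invariant map $\phi$ has a unique invariant extension to $W\otimes I$. This proves the first assertion.

Equations \eqref{E1} and \eqref{E2} imply
\begin{equation}\label{jump}
\Phi(\sigma w;1,1)=-\Phi(w;\sigma'-q^D\sigma^\dagger,1)
\end{equation}
for every formal section $\sigma$. So any solution of these two equations restricts to a formal block, and $\phi(\nu w)=-\Phi(w;\ell,1)$. Since $\partial(q^Du)=[\ell,q^Du]$, the map $\partial\Phi(w;a,b)-\Phi(w;a\ell,b)$ also satisfies \eqref{E1} and \eqref{E2}. It restricts to $\partial\phi+\phi\circ\nu$. The remaining assertions follow from uniqueness.
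\end{proof}

So far only commutators have been used at $p'$. The Jacobi identity there follows from the Jacobi identity at the $p_i$.

\begin{lemma}\label{transfer}
Let $M$ be a $U$-bimodule in which every vector is killed on the left by $\g_d$ for $\re d\ll0$ and on the right by $\g_d$ for $\re d\gg0$. Let $\psi:W\otimes M\to\C$ satisfy \eqref{ward}. Then $M_0=\{m:\psi(W\otimes m)=0\}$ is a sub-bimodule, and $M/M_0$ is a weak $g$-twisted module under the left action.
\end{lemma}

\begin{proof}
The complement of the $p_i$ is an affine curve. So the expansions of a section at $p',p''$ can be prescribed to any finite order. By \eqref{ward}, $M_0$ is a sub-bimodule. Next take $\sigma=\eta\one$, where $\eta$ is a one-form with residue $1$ at $p'$ and regular at $p''$. The residue theorem shows that $\one[-1]$ is the identity on $M/M_0$.

Let $f$ be a meromorphic section of $E^k\boxtimes E^k$ with poles on the diagonal and where one variable is a marked point. Let $\zeta\in W\otimes M$. Expand $f$ in the second variable at a marked point $\tilde p$, and apply the resulting modes to $\zeta$. Finitely many terms contribute, and their coefficients lie in $\cL(\tX)$. Apply these coefficients through their expansions at all marked points $p$. The result is killed by $\psi$. Sum over $\tilde p$, and subtract the same expression with the variables treated in the opposite order.

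The terms with $p\ne\tilde p$ cancel. The terms with $p=\tilde p$ give the sum in \eqref{jacobi}. Since $\mu(f)\in\cL(\tX)$, we obtain
\[
\sum_p\psi(\mathcal J_p(f)\zeta)=0,
\]
where $\mathcal J_p(f)$ is \eqref{jacobi} for the expansion of $f$ at $(p,p)$. The terms with $p=p_i$ vanish. For fixed pole orders and fixed $\zeta$, each term depends only on a finite jet of $f$. The square of an affine curve is affine, so we can prescribe this jet arbitrarily at $(p',p')$ and make it zero at $(p'',p'')$. Hence \eqref{jacobi} vanishes on $M/M_0$.
\end{proof}

\begin{prop}\label{formal}
The map $\cS$ is an isomorphism from $\CB(\tX;W\otimes\E)$ onto the space of horizontal formal blocks.
\end{prop}

\begin{proof}
Given $\psi$, the map $\Phi(w;a,b)=\sum_\lambda\psi(w\otimes aq^{L(0)}e_\lambda b)$ satisfies \eqref{E1}--\eqref{E3}. So $\cS\psi$ is a horizontal formal block. If $\cS\psi=0$, then $\Phi=0$ by uniqueness, and hence $\psi=0$.

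Conversely, let $\phi$ be a horizontal formal block, with extension $\Phi$ taking values in $\F_{\ge r_0}$. Make the free left module $\bigoplus_{\lambda\in\C}U\epsilon_\lambda$ a bimodule by setting $\epsilon_\lambda b=b\epsilon_{\lambda-d}$ for $b\in U_d$. Define $\psi(w\otimes a\epsilon_\lambda)$ to be the coefficient of $\tau^0q^\lambda$ in $\Phi(w;a,1)$. By \eqref{E1}, $\psi(w\otimes a\epsilon_\lambda b)$ is the same coefficient in $\Phi(w;a,b)$.

Thus $\psi$ descends to the quotient $M$ by the sub-bimodule generated by the $\epsilon_\lambda$ with $\re\lambda<r_0$. By \eqref{E2}, Lemma \ref{transfer} applies. So the image $\bar\epsilon_\lambda$ in $M/M_0$ generates an object of $\cC_g$.

By \eqref{E3}, the term of $\phi(w)$ with exponent $\lambda$ is
\begin{equation}\label{term}
q^\lambda\sum_{m\ge0}\frac{(2\pi i\tau)^m}{m!}\,\psi\bigl(w\otimes(\ell-\lambda)^m\bar\epsilon_\lambda\bigr),
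\end{equation}
and this sum is finite. For every $m_0$, the components of $\bar\epsilon_\lambda$ of weight different from $\lambda$ lie in the span of the $(\ell-\lambda)^m\bar\epsilon_\lambda$ with $m\ge m_0$. They therefore pair to zero with every $w$, and so they vanish. Thus $\bar\epsilon_\lambda$ has weight $\lambda$.

Consequently $ae_\lambda=0$ implies $a\bar\epsilon_\lambda=0$. Hence $\psi$ defines a block on $W\otimes\E$, and \eqref{term} says that $\cS\psi=\phi$.
\end{proof}

\section{Convergence of sewing}

Multiplying $x$ and $y$ by positive constants only translates $\tau$. So we may assume $r',r''>3$.

For $T\ge1$, let $S_T=\{\tau:|\re\tau|<1,\ \im\tau>T\}$. For $f\in\F$ and $0<\theta\le\pi$, put
\[
\|f\|_{T,\theta}=\sum_{\re\lambda>0}\ \sup_{\tau\in S_T}|f_\lambda(\tau)|\,e^{\theta\re\lambda\,\im\tau}.
\]
We call $f$ \emph{$T$-convergent} if this is finite for some $\theta$. We use the same notion for series with coefficients in a Banach space.

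\begin{lemma}\label{series}
The $T$-convergent series form a ring. Summation is an injective homomorphism from this ring to the holomorphic functions on $S_T$.
\end{lemma}

\begin{proof}
The norm is submultiplicative on series supported in $\re\lambda>0$. A fixed monomial $\tau^jq^\lambda$ grows at most exponentially in $\im\tau$ on $S_T$. So multiplication by it preserves finiteness of the norm if $\theta$ is replaced by $\theta/2$. This proves the first assertion.

Suppose that $f\ne0$ has sum zero, and let $r$ be the least real part of its exponents. For $r_1>0$, the terms with $\re\lambda>r_1$ sum to $O(e^{-\theta r_1\im\tau})$. Taking $r_1$ large, we see that $e^{2\pi rt}\sum_{\re\lambda=r}f_\lambda(it)$ tends to zero as $t\to+\infty$. This is a nonzero exponential polynomial with purely imaginary exponents, a contradiction.
\end{proof}

\begin{lemma}\label{sections}
For each $k$, the map $s$ and a number $T_k$ can be chosen as follows. For $\sigma\in\cL^k(\tX)$ and $w\in W$, the series $(J\sigma)w$ is $T_k$-convergent, with coefficients in a finite-dimensional subspace of $W$. For $\tau\in S_{T_k}$, its sum is the action on $w$ of a section $(J\sigma)(\tau)\in\cL^k(X_\tau)$. Every element of $\cL^k(X_\tau)$ arises in this way. Similarly, $\nu$ sums to a section with jump $\ell$.
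\end{lemma}

\begin{proof}
Since $H^1(F^k)=0$, Grauert's theorem gives a Cauchy kernel $\kappa(z,x)$ for $F^k$. It is holomorphic in $x$ for $0<|x|<r'$. As a section of $F^k$ in $z$, its only singularity is a simple pole at $z=x$ with residue the identity. For $b\in\sV_+$, define $s(b)$ outside a circle about $p'$ by integrating $b$ against $\kappa$ over that circle. Inside the circle, $s(b)$ continues as $b$ plus the same integral. Use $p''$ in the same way for $b\in\sV_-$.

Complete $\sV^k_g$ in the $\ell^1$-norm for the basis $v[n]$, where $v$ runs through a homogeneous basis of $V_{\le k}$. The corresponding basis at $p''$ gives an equivalent norm, since $\dagger$ intertwines multiplication by $y$ and by $x^{-1}$. The basis vectors in $\sV_+$ have $n$ bounded above, so they are uniformly bounded on $1\le|x|\le3$. The same holds for $\sV_-$ and $y$.

Integrating over the circles of radius $1$, we see that $s$ extends continuously to $\ell^1$, with values in sections outside the closed unit discs. In particular, each Laurent coefficient of $s(b)$ at $p_i$ is a bounded linear function of $b$. Integrating over the circles of radius $3$ and using Cauchy's estimates at radius $2$, we see that $K$ is bounded on $\ell^1$.

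The imaginary parts of the degrees in $\sV^k_g$ take finitely many values, and the Jordan blocks of $D$ there have bounded size. So on $S_T$ the part of $Q$ in degree $d$ has norm $O(|\tau|^me^{-2\pi|\re d|\im\tau})$, uniformly in $d$, for a fixed $m$. Only $|\re d|\ge1$ occurs in $QK$. Hence $\|QK\|_{T_k,\pi}<1/2$ for large $T_k$, and \eqref{J} gives the convergence assertions.

The sum $(J\sigma)(\tau)$ has jump zero. Its Laurent series on the neck converges for $1<|x|<2$ and for $1<|y|<2$, and hence in between. So it is a section on $X_\tau$. The same argument applies to $\nu$.

Conversely, let $\tilde\sigma\in\cL^k(X_\tau)$. Then $j_0\tilde\sigma\in\ell^1$, and $\sigma=\tilde\sigma-s(j_0\tilde\sigma)$ has $j_0\sigma=0$. So $\sigma$ extends meromorphically to $\tX$. Since $1-Q(\tau)K$ is invertible, $\tilde\sigma=(J\sigma)(\tau)$.
\end{proof}

Put $T=\max_{k\le k_0}T_k$, and use the same $N$ in \eqref{Fk} for all $k\le k_0$. We now repeat the proof of Lemma \ref{reduce}. Choose the sections $\sigma$ in that proof on $\tX$, vanishing to order $k$ at $p'$ and $p''$, and replace them by $J\sigma$. The correction $J\sigma-\sigma$ has coefficients in $\F_{\ge1}$ and poles of order less than $N$ at the $p_i$. So the same induction gives
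\[
\rho:W\to W_0\otimes(\C+\F_{\ge1}),\qquad\|\rho(w)\|_{T,\pi}<\infty .
\]
Every formal block satisfies $\phi=\phi\circ\rho$. After summation, so does every block on $X_\tau$ for $\tau\in S_T$. The coefficients of $\nu$ also lie in $\C+\F_{\ge1}$. Hence, in both settings, the restriction $f$ of a horizontal block to $W_0$ satisfies
\begin{equation}\label{ode}
\partial f=(\Theta_0+\Theta_1)f,
\end{equation}
where $\Theta_0$ is a constant matrix and $\Theta_1$ is $T$-convergent with entries in $\F_{\ge1}$.

\begin{lemma}\label{solve}
Every solution of \eqref{ode} in $W_0^*\otimes\F$ is $T$-convergent. Every holomorphic solution on $S_T$ is the sum of such a solution.
\end{lemma}

\begin{proof}
Let $f^>$ be the part of a formal solution with $\re\lambda>r$, for large $r$. Then $(\partial-\Theta_0)f^>=\Theta_1f^>+f^0$, where $f^0$ is supported in $\re\lambda>r$ and has finite norm for $\theta=\pi/2$. On $W_0^*\otimes q^\lambda\C[\tau]$ with $\re\lambda>r$, the inverse of $\partial-\Theta_0$ is
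\[
F(\tau)\longmapsto2\pi\int_0^\infty e^{2\pi t\Theta_0}F(\tau+it)\,dt .
\]
Its norm is at most $2\pi/(\theta r-2\pi\|\Theta_0\|)$. For large $r$, the operator $(\partial-\Theta_0)^{-1}\Theta_1$ is therefore a contraction. The resulting Neumann series equals $f^>$ formally, which proves convergence.

The operator $\partial-\Theta_0$ is surjective on every $W_0^*\otimes q^\lambda\C[\tau]$. So each solution of $\partial f=\Theta_0f$ with a single exponent extends to a formal solution of \eqref{ode}, by successively adding terms of larger real exponent. This gives $\dim W_0$ linearly independent formal solutions. Their sums are linearly independent by Lemma \ref{series}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi$ be a horizontal formal block. By Lemma \ref{solve} and the identity $\phi=\phi\circ\rho$, each $\phi(w)$ is $T$-convergent, with $\theta$ independent of $w$. By Lemma \ref{sections}, the sum kills $\cL^k(X_\tau)W$ for $\tau\in S_T\cap S_{T_k}$. A section on one fibre extends holomorphically over any relatively compact rectangle in $S_T$. So the identity theorem gives the same conclusion for all $\tau\in S_T$. Thus the sum is a horizontal family of blocks on $S_T$.

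Conversely, take a horizontal family of blocks on $S_T$. Its restriction to $W_0$ is the sum of a formal solution $f$ of \eqref{ode}, so the family is the sum of $\phi=f\circ\rho$. By Lemmas \ref{series} and \ref{sections}, $\phi$ kills every $(J\sigma)w$. Hence $\phi$ is a formal block. The formal block $\partial\phi+\phi\circ\nu$ vanishes on $W_0$, so it is zero.

By Proposition \ref{formal} and Lemma \ref{series}, $\cS$ therefore identifies $\CB(\tX;W\otimes\E)$ with the horizontal families on $S_T$. By Theorem \ref{connection}, these continue to the half-plane $|q|<r'r''$, and evaluation at any $\tau$ is an isomorphism onto $\CB(X_\tau;W)$. It remains to show that the series $\phi=\cS\psi=\sum\phi_\lambda$ itself converges on this half-plane.

Let $\Gamma\subset\C$ be the group generated by $1$, $\Lambda$ and the degrees in $\sV_g$. It is finitely generated, by Proposition \ref{weights} and because $V$ is finitely generated. For $t$ in the complex torus $\Hom(\Gamma,\C^\times)$, let $t^D$ act as $t(d)$ in degree $d$. Write $t(1)=e^{2\pi i\beta}$. Then $t^D=e^{2\pi i\beta D}h_t$, where $h_t$ acts on the generalized $a$-eigenspace of $A$ by
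\[
h_t=t(a)^{-1}e^{2\pi i\beta(a+\mathcal N)} .
\]
The function $t(a)^{-1}e^{2\pi i\beta a}$ is a character of $\Gamma/\Z$, and $\mathcal N$ is a derivation. So $h_t$ is an automorphism of $V$ commuting with $g$.

Dividing $y$ by $t(1)$ and changing the framing at $p''$ by $h_t$ thus gives a twisted surface $\tX_t$ on which $\sigma^\dagger$ is replaced by $t^D\sigma^\dagger$. The formula $\psi_t(w\otimes ae_\lambda)=t(\lambda)\psi(w\otimes ae_\lambda)$ defines a block on $\tX_t$, and
\[
\cS\psi_t=\sum_\lambda t(\lambda)\phi_\lambda .
\]

Let $O$ be a relatively compact neighbourhood of the compact torus $\Hom(\Gamma,U(1))$. By Proposition \ref{weights}, there is a constant $C_0$ with $|t(\lambda)|\le C_0e^{C_0\re\lambda}$ for $t\in O$ and $\lambda\in\Lambda$. By the definition of the norm, $\cS\psi_t(w)$ converges normally on $S_{T'}\times O$, for some $T'$ independent of $w$.

For each $t$, the first part of the proof continues this sum to a horizontal family $F(\tau,t)$ on $|q\,t(1)|<r'r''$. The sewn surfaces form a holomorphic family locally in $(\tau,t)$. By Lemma \ref{reduce}, equation \eqref{tau} is locally a finite linear system in $\tau$ with coefficients holomorphic in $(\tau,t)$. Hence $F$ is jointly holomorphic.

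In particular, for $|q|<r'r''$, the function $F(\tau,t)(w)$ is holomorphic in $t$ near the compact torus. Its Laurent coefficients are holomorphic in $\tau$. They equal $\phi_\lambda(w)$ on $S_{T'}$, and hence everywhere. The Laurent series converges absolutely at $t=1$, locally uniformly in $\tau$. This is the required convergence.

Finally, suppose that $\tX$ and $\psi$ depend on a parameter. Locally, Grauert's theorem provides the Cauchy kernels, and the sections used to define $\rho$, holomorphically in the parameter. Each $\phi_\lambda(w)$ is holomorphic in the parameter, and its degree in $\tau$ is less than $\dim e_\lambda\E e_\lambda$. So the estimates above hold with a supremum over a compact set of parameters included in each term of the norm. In the last step, the parameter is carried along with $t$.
\end{proof}

\section{Pseudo-traces and modular invariance}

We first express Theorem \ref{main} in terms of the pseudo-traces of \cite{M,AN}. Let $B$ be a finite-dimensional algebra with a symmetric linear function $f$. For an endomorphism $\alpha$ of a finitely generated projective right $B$-module with dual basis $(m_i,m_i^*)$, put
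\[
\tr^f\alpha=\sum_if(m_i^*(\alpha m_i)).
\]
This is independent of the dual basis and is cyclically invariant.

A \emph{trace datum} on $\tX$ consists of $(B,f)$, a module $M\in\cC_g$ and a block $\chi\in\CB(\tX;W\otimes M\otimes M')$. We require that $B$ act on $M$ from the right by module endomorphisms, that each $M_{[\lambda]}$ be $B$-projective, and that the operators $\chi(w)$ be $B$-linear. Its \emph{pseudo-$q$-trace} is
\[
\tr^f_M\chi(w)q^{L(0)}=\sum_\lambda\tr^f\bigl(e_\lambda\chi(w)q^{L(0)}|_{M_{[\lambda]}}\bigr).
\]

\begin{prop}\label{pseudo}
The pseudo-$q$-traces of trace data are exactly the series $\cS\psi$. Hence they converge for $|q|<r'r''$, and every block on $X_\tau$ is a pseudo-$q$-trace.
\end{prop}

\begin{proof}
Given a trace datum, put $\psi(w\otimes a)=\tr^f(a\chi(w))$ for $a\in\E$. By cyclic invariance, $\psi$ satisfies \eqref{ward} and $\cS\psi$ is the pseudo-$q$-trace.

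For the converse we use a square-zero extension, as in \cite{F,H4}. Let $\mathbb T$ be the quotient of $\E\otimes W\otimes\E$, with elements written $a[w]b$, by the relations
\[
a[\sigma w]b+a[w]\sigma'b-a\sigma^\dagger[w]b=0 .
\]
It is an $\E$-bimodule. Each $e_{\lambda'}\mathbb Te_\lambda$ is a space of coinvariants, so it is finite dimensional by Lemma \ref{reduce}. Form the algebra $\mathbb A=\E\oplus\mathbb T$ with $\mathbb T^2=0$. Given $\psi$, define a symmetric linear function $f$ on $\mathbb A$ by $f(\E)=0$ and $f(a[w]b)=\psi(w\otimes ba)$.

Put $M=\mathbb Ae\in\cC_g$ and $B=e\mathbb Ae$. Let $\chi(w)$ be left multiplication by $\sum_{\lambda',\lambda}e_{\lambda'}[w]e_\lambda$. By the defining relations of $\mathbb T$, this is a $B$-linear block. By \eqref{full}, we can write $e_\lambda=\sum a_ib_i$ with $a_i\in e_\lambda\E e$ and $b_i\in e\E e_\lambda$. The $a_i$ and left multiplication by the $b_i$ form a dual basis of $M_{[\lambda]}$. So $M_{[\lambda]}$ is projective, and left multiplication by $z\in e_\lambda\mathbb Ae_\lambda$ has pseudo-trace $\sum f(b_iza_i)=f(z)$. Taking $z=e_\lambda[w]q^{L(0)}e_\lambda$ gives the corresponding term of $\cS\psi(w)$.
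\end{proof}

Now consider the tori $\C/(\Z+\Z\tau)$, with coordinate $u$, marked points $u_1,\dots,u_n$ and local coordinates $u-u_i$. Let $\mathcal T_n$ be the universal cover of the space of all $(u_1,\dots,u_n;\tau)$ for which the marked points are distinct. A framed flat $G$-bundle $P$ on one punctured torus extends isomonodromically over $\mathcal T_n$. No commutativity is assumed of its monodromies.

\begin{defn}
The space $\mathcal Z(P;W)$ of \emph{genus-one correlation functions} consists of the holomorphic families of blocks $F$ on $\mathcal T_n$ such that
\[
\partial_{u_i}F(w)=F(L(-1)_iw),\qquad\partial_\tau F(w)=-F\bigl((\xi\omega\,du)w\bigr).
\]
Here $\xi$ is meromorphic with poles at the marked points, $\xi(u+1)=\xi(u)$ and $\xi(u+\tau)=\xi(u)+1$.
\end{defn}

These are the equations \eqref{horizontal}. If $\zeta$ is an elliptic function, then $\zeta\omega\,du$ is itself a global section. So vertical vector fields act as zero, and the connection is independent of the lifts. The central term in its curvature vanishes because the lift of $\partial_{u_i}$ has constant coefficients. Hence the connection is flat, and $\mathcal Z(P;W)$ is isomorphic to the space of blocks at any point.

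In the region
\begin{equation}\label{region}
\im\tau>\max_{i,j}\im(u_i-u_j),
\end{equation}
the torus is obtained by sewing the sphere with coordinate $x=e^{2\pi iu}$ at $0$ and $\infty$. Cut $P$ along the neck and choose a framing there. This gives a twisted sphere $\tX$, with some monodromy $g$ at $0$.

The block $\chi$ of a trace datum on $\tX$ extends uniquely to a multivalued family $\chi(w;u)$ with $\partial_{u_i}\chi(w;u)=\chi(L(-1)_iw;u)$. It remains $B$-linear, by the naturality in Theorem \ref{connection}. For $n=1$ it is a twisted (logarithmic) intertwining operator.

\begin{thm}\label{modular}
The shifted pseudo-$q$-traces
\begin{equation}\label{shifted}
\tr^f_M\chi(w;u)\,q^{L(0)-\cc/24}
\end{equation}
converge absolutely in the region \eqref{region}. Their analytic continuations are exactly the elements of the finite-dimensional space $\mathcal Z(P;W)$.

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$. Choose a lift of its action to $\mathcal T_n$ and a branch of $\log(c\tau+d)$. Then
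\[
(F|\gamma)(w;u;\tau)=F\Bigl((c\tau+d)^{-L(0)}w;\ \frac u{c\tau+d};\ \frac{a\tau+b}{c\tau+d}\Bigr)
\]
defines an isomorphism $\mathcal Z(P;W)\to\mathcal Z(\gamma^*P;W)$. In particular, every modular transform of a shifted pseudo-$q$-trace is a shifted pseudo-$q$-trace.
\end{thm}

\begin{proof}
By Theorem \ref{main} and Proposition \ref{pseudo}, the series converges locally uniformly in $(u;\tau)$ to a family of blocks. The equations in $u_i$ hold termwise. In the coordinate $x$, the section $(2\pi i)^{-1}\omega\,du$ becomes $\ell-\frac{\cc}{24}\one[-1]$. This is therefore the jump of $(2\pi i)^{-1}\xi\omega\,du$. By the residue theorem, a section $\eta\one$ with jump $\one[-1]$ acts on $W$ as $-1$. So the equation in $\tau$ reads
\[
\partial F(w)=-F(\nu w)-\tfrac{\cc}{24}F(w),
\]
and \eqref{shifted} satisfies it by \eqref{tau}. Thus \eqref{shifted} defines an element of $\mathcal Z(P;W)$. Every element arises, since it is determined by its value at one point and Proposition \ref{pseudo} supplies every value.

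The map $u\mapsto u/(c\tau+d)$ identifies the tori with parameters $\tau$ and $\gamma\tau$. The chosen logarithm identifies the framings. The local coordinates are rescaled by $c\tau+d$, and the factor $(c\tau+d)^{-L(0)}$ takes blocks to blocks under this rescaling. The rescaling adds $c(c\tau+d)^{-1}z_i\partial_{z_i}$ to the local form of a lift of $\partial_\tau$. In \eqref{horizontal}, this is exactly the term produced by differentiating $(c\tau+d)^{-L(0)}$. Since the connection is independent of the lifts, $F|\gamma$ is horizontal. The inverse map is obtained from $\gamma^{-1}$.
\end{proof}

\begin{rema}
The operators $\chi(w;u)$ are iterated products of twisted intertwining operators. To see this, suppose that $p'$ and $p''$ lie on different components of a surface with two components, carrying modules $W^{(1)}$ and $W^{(2)}$. The coinvariants of $W^{(2)}\otimes\E$ on the second component form a module $M\in\cC_g$, by Lemma \ref{reduce}. Then $\psi$ is a block for $W^{(1)}\otimes M$, and $w\mapsto\sum_\lambda[w\otimes e_\lambda]$ is a block for $W^{(2)}\otimes M'$. The series $\cS\psi$ is their ordinary contraction. For $\im u_1<\dots<\im u_n$, apply Theorem \ref{main} in this form successively to circles $|x|=\mathrm{const}$ separating the marked points.
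\end{rema}

We now specialize to twisted vertex operators. Let $\mathcal U$ be the operator on $V$ that converts the coordinate $u$ into the coordinate $x-1$. It is denoted by $\mathcal U(1)$ in \cite{HY}. For commuting $g,h\in G$, let $\mathcal Z(g,h)$ be the set of functions
\begin{equation}\label{onepoint}
F(v,\tau)=\tr^f_M\,\hat h\,Y^g(\mathcal Uv,1)\,q^{L(0)-\cc/24},
\end{equation}
where $B,f,M$ are as in a trace datum and $\hat h$ is a $B$-linear operator on $M$ satisfying \eqref{hhat}.

\begin{cor}\label{vertex}
For all commuting $g,h\in\mathrm{Aut}(V)$, the series \eqref{onepoint} converge absolutely on the upper half-plane, and $\mathcal Z(g,h)$ is a finite-dimensional vector space. The map
\[
F(v,\tau)\longmapsto F\Bigl((c\tau+d)^{-L(0)}v,\frac{a\tau+b}{c\tau+d}\Bigr)
\]
is an isomorphism from $\mathcal Z(g,h)$ onto $\mathcal Z(g^ah^c,g^bh^d)$.
\end{cor}

\begin{proof}
Take $n=1$, $W=V$ and $u_1=0$. Let $P$ be the bundle whose sections satisfy $\sigma(u+1)=g\sigma(u)$ and $\sigma(u+\tau)=h^{-1}\sigma(u)$. By Lemma \ref{vacuum}, the series \eqref{shifted} are the series \eqref{onepoint}. We have
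\[
\frac1{c\tau+d}=a-c\,\gamma\tau,\qquad\frac\tau{c\tau+d}=-b+d\,\gamma\tau .
\]
So $\gamma^*P$ is the bundle attached to $(g^ah^c,g^bh^d)$, and Theorem \ref{modular} applies.
\end{proof}

\section{Rational vertex operator algebras}

In this section we assume that $V$ is strongly rational. In addition to our standing assumptions, this means that $\cC_1$ is semisimple and $V'\cong V$. For $g$ of finite order, the following theorem is due to Carnahan and Miyamoto \cite{CM}.

\begin{thm}\label{rational}
For every $g\in\mathrm{Aut}(V)$, every weak $g$-twisted module is a direct sum of simple objects of $\cC_g$.
\end{thm}

\begin{proof}
A weak module is the sum of its finitely generated submodules. So it suffices to show that every monomorphism in $\cC_g$ splits. We may assume that there is a nonzero $Z\in\cC_g$.

Take two copies of the sphere of Lemma \ref{vacuum} with $h=1$. Insert $M_1,M_2'$ on the first and $Z,Z'$ on the second, and sew them at their untwisted points. Let $H(M_1,M_2)$ be the resulting space of four-point blocks. Theorem \ref{main} and \eqref{ss} decompose it as a direct sum over the simple $V$-modules. Since $V'\cong V$, the summand belonging to $V$ is $\Hom_V(M_1,M_2)\otimes\End_VZ$. So there are natural maps
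\[
\Hom_V(M_1,M_2)\xrightarrow{\ \iota\ }H(M_1,M_2)\xrightarrow{\ \pi\ }\Hom_V(M_1,M_2),\qquad\pi\iota=1 .
\]

Deform the four-point sphere isomonodromically until a neck separates $M_2',Z$ from $M_1,Z'$. The monodromy group is generated by $g$, so the monodromy around this neck is trivial. Theorems \ref{connection} and \ref{main}, with \eqref{ss}, give a natural isomorphism
\[
H(M_1,M_2)\cong\bigoplus_iK_i(M_2)\otimes K_i'(M_1).
\]
Here $i$ indexes the simple $V$-modules, and $K_i(M_2)$, $K_i'(M_1)$ are spaces of three-point blocks with $M_2'$ and $M_1$ inserted, respectively.

Let $\alpha:M_1\to M_2$ be injective. Its transpose is surjective, so each $K_i(\alpha)$ is injective. Choose linear left inverses $r_i$, and put $r=\bigoplus_ir_i\otimes1$. This is a map $H(M,M_2)\to H(M,M_1)$, natural in $M$. Define $\beta=\pi r\iota(1_{M_2})\in\Hom_V(M_2,M_1)$. Naturality in the first variable gives $\beta\alpha=\pi r\iota(\alpha)$. Naturality of $\iota$ in the second variable gives $r\iota(\alpha)=\iota(1_{M_1})$. Hence $\beta\alpha=1_{M_1}$.
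\end{proof}

A simple $g$-twisted module is \emph{$h$-stable} if it admits a nonzero operator $\hat h$ satisfying \eqref{hhat}. Such an operator is unique up to a scalar.

\begin{cor}\label{ordinary}
In every genus and for every flat $\mathrm{Aut}(V)$-bundle, ordinary $q$-traces give an isomorphism
\[
\bigoplus_{M\in\cC_g\ \mathrm{simple}}\CB(\tX;W\otimes M\otimes M')\cong\CB(X_\tau;W).
\]
For commuting $g,h$, the ordinary traces \eqref{onepoint} over the $h$-stable simple $g$-twisted modules form a basis of $\mathcal Z(g,h)$. The number of these modules depends only on the $SL_2(\Z)$-orbit of $(g,h)$. In particular, the number of simple $g$-twisted modules equals the number of $g$-stable simple $V$-modules.
\end{cor}

\begin{proof}
The first statement follows from Theorems \ref{main} and \ref{rational} and \eqref{ss}. The others follow from Lemma \ref{vacuum} and Corollary \ref{vertex}.
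\end{proof}

\begin{cor}
Suppose that $V$ is holomorphic, that is, $V$ is its only simple module. Then each $g\in\mathrm{Aut}(V)$ has a unique simple twisted module $V(g)$. On every connected twisted surface that has positive genus or at least three marked points,
\[
\dim\CB\Bigl(X;\bigotimes_iV(g_i)\Bigr)=1 .
\]
For commuting $g,h$, the function $Z(g,h;\tau)=\tr_{V(g)}\hat h\,q^{L(0)-\cc/24}$ is holomorphic on the upper half-plane, and $Z(g,h;\gamma\tau)$ is a nonzero constant multiple of $Z(g^ah^c,g^bh^d;\tau)$.
\end{cor}

\begin{proof}
The first statement follows from Corollary \ref{ordinary}. By uniqueness, $V(g)'\cong V(g^{-1})$, and $V(g)$ is $h$-stable whenever $h$ commutes with $g$. So $\mathcal Z(g,h)$ is one dimensional, and Corollary \ref{vertex} gives the last statement.

The dimension of the space of blocks is unchanged by isomonodromic deformations and by changes of framing. By Corollary \ref{ordinary}, it is also unchanged by sewing. So it suffices to treat a sphere with three marked points and monodromies $g,h,(gh)^{-1}$, where $g,h$ are arbitrary.

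Consider the four-point sphere with monodromies $g,h,h^{-1},g^{-1}$. Cut it along the circle enclosing $h,h^{-1}$. Lemma \ref{vacuum} shows that its space of blocks has dimension $1$. Cutting instead along the circle enclosing $g,h$ writes this dimension as a product of two nonnegative integers, one of which is the required dimension. Both are therefore $1$.
\end{proof}

\end{document}
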